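\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lie}{Lie}

\title{The Gregory--Laflamme transition is of second order in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study static vacuum black strings in spacetime dimension $D$. Numerical work and formal expansions in $1/D$ predict that, for large $D$, the non-uniform strings which branch off at the Gregory--Laflamme period are lighter than the critical string and have larger horizon area than the uniform string of the same mass. We prove this for all sufficiently large $D$, from the critical mass down to an exponentially small fraction of it. We also prove that the periodic solutions of the large $D$ effective equation are limits of exact solutions of the Einstein equation.
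\end{abstract}

\section{Introduction}

We study the static vacuum Einstein equation
\begin{equation}\label{E}
\Ric(\mathbf g)=0,\qquad \mathbf g=-N^2dt^2+g_\Sigma ,
\end{equation}
in dimension $D=n+4$, with one periodic space direction. It is equivalent to the system $\Delta N=0$, $\nabla^2N=N\Ric(g_\Sigma)$ on $\Sigma$. We put $m=n+1$, and write $d\Omega^2$ and $\Omega$ for the metric and the volume of the unit sphere $S^m$.

\begin{definition}
A \emph{black string} of period $L$ is a smooth $O(m+1)$-invariant solution of \eqref{E} on $\Sigma=[0,\infty)\times S^1\times S^m$ with the following properties.
\begin{enumerate}
\item $N>0$ in the interior, while $N=0$ and $|dN|=\kappa>0$ on the horizon $\partial\Sigma$.
\item Outside a compact set there are coordinates $(w,z)\in\R^{n+2}\times\R/L\Z$ in which the derivatives of order $j\le2$ of $N-1$ and of $g_\Sigma-|dw|^2-dz^2$ are $O(|w|^{-n-j})$.
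\end{enumerate}
It is \emph{non-uniform} if the radius of the spheres $S^m$ is not constant on the horizon.
\end{definition}

Let $A$ be the area of the horizon, so that the entropy is $A/4$. The mass and the free energy are
\[
M=\frac1{16\pi}\lim_{r\to\infty}\int_{|w|=r}\bigl(\partial_j(g_\Sigma)_{ij}-\partial_i(g_\Sigma)_{jj}\bigr)\nu^i,\qquad F=M-\frac{\kappa A}{8\pi},
\]
where the indices include $z$. The basic example is the uniform string
\[
-\Bigl(1-\frac{r_0^n}{r^n}\Bigr)dt^2+\Bigl(1-\frac{r_0^n}{r^n}\Bigr)^{-1}dr^2+r^2d\Omega^2+dz^2,\qquad \kappa=\frac n{2r_0}.
\]
For any black string of positive mass we define $r_U$, $A_U$ and $\lambda$ by
\begin{equation}\label{U}
16\pi M=(n+1)\Omega Lr_U^n,\qquad A_U=\Omega Lr_U^{n+1},\qquad \lambda=L/r_U .
\end{equation}
Thus $r_U$ and $A_U$ are the radius and the area of the uniform string with the same mass and period. The numbers $\lambda$ and $A/A_U$ are invariant under scaling.

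Gregory and Laflamme \cite{GL} found that long uniform strings are transversally unstable. The critical period is given by the negative mode of the Riemannian Schwarzschild metric \cite{GPY,Re}. Let $-k_\GL^2$ be the bottom of the spectrum of the Lichnerowicz Laplacian of that metric, acting on $O(2)\times O(m+1)$-invariant symmetric tensors on $\R^2\times S^m$. The critical value of $\lambda$ is
\[
\lambda_\GL=\frac{2\pi}{k_\GL r_0}.
\]
If $M_\GL(L)$ is the mass of the critical string of period $L$, then
\begin{equation}\label{mass-lambda}
M/M_\GL(L)=(\lambda_\GL/\lambda)^n,
\end{equation}
and the unstable side is $M<M_\GL(L)$. Collingbourne \cite{C} gave a proof of the linear instability for $D=5$. Hollands and Wald \cite{HW} showed that long strings admit perturbations of negative canonical energy. Uniqueness for short periods is studied in \cite{APW,AP}.

Horowitz and Maeda \cite{HM} proposed that an unstable string settles down to a non-uniform one. Since the mass cannot grow and the area cannot decrease, this requires static solutions with
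\begin{equation}\label{goal}
M<M_\GL(L),\qquad A>A_U .
\end{equation}
Gubser \cite{G} for $D=5$ and Wiseman \cite{W} for $D=6$ computed the branch of non-uniform strings which starts at the critical period, and found the opposite inequalities. Sorkin \cite{So} discovered that the signs change with the dimension. According to his computation \eqref{goal} holds near the critical string for $D\ge14$. In that case the transition is said to be of second order. See \cite{FMR} for numerical results at finite amplitude.

The change of sign was explained by expansions in $1/D$. Emparan, Shiromizu, Suzuki, Tanabe and Tanaka \cite{ESSTT} derived the effective equation
\begin{equation}\label{eff}
P''+\tfrac12(P')^2+\ell^2P=0,\qquad y\in\T=\R/2\pi\Z ,
\end{equation}
for the profile of the horizon, where $\ell$ is a rescaled period. Suzuki and Tanabe \cite{ST} and Emparan, Luna, Mart\'inez, Suzuki and Tanabe \cite{ELMST} carried the expansion to higher orders and computed the mass and the entropy. These papers are the closest to ours, and the limiting formulas below, including the constants $1/24$ and $1/96$, are their predictions. The arguments there are formal. We know of no earlier proof, in any dimension, that black strings satisfying \eqref{goal} exist.

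The solutions of \eqref{eff} which we use are the following.

\begin{proposition}\label{ode}
There is a smooth family $(P_a,\ell_a)$, $a\in\R$, of even solutions of \eqref{eff} with $P_a(0)-P_a(\pi)=2a$, $P_{-a}(y)=P_a(y+\pi)$ and $\ell_{-a}=\ell_a$. As $a\to0$,
\[
P_a=a\cos y+O(a^2),\qquad \ell_a=1+\frac{a^2}{24}+O(a^4).
\]
Moreover $\partial_a\ell_a>0$ for $a>0$, and $\ell_a\to\infty$ as $a\to\infty$.
\end{proposition}

We prove two theorems. The first says that any compact part of this family describes exact solutions when $n$ is large.

\begin{theorem}\label{main1}
Let $a_1>0$. For all sufficiently large $n$ there is a smooth family $\mathbf g_a$, $|a|\le a_1$, of black strings with $\kappa=1/2$ such that the following hold, with constants depending only on $a_1$.
\begin{enumerate}
\item The period is $2\pi\sqrt n\,(\ell_a+O(n^{-1/4}))$ and the metric of the horizon is
\[
n\bigl(\ell_a+O(n^{-1/4})\bigr)^2dy^2+\bigl(n+P_a(y)+O(|a|n^{-1/4})\bigr)^2d\Omega^2 .
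\]
In particular $\mathbf g_a$ is non-uniform for $a\ne0$.
\item $\mathbf g_0$ is the uniform string with $r_0=n$ and $\lambda=\lambda_\GL$.
\end{enumerate}
\end{theorem}

The second theorem is our main result. It determines the order of the transition and gives \eqref{goal} along the whole family. We write $\langle\cdot\rangle$ for the mean over $\T$.

\begin{theorem}\label{main2}
\begin{enumerate}
\item Let $a_1>0$ and let $n$ be sufficiently large. For $0<a\le a_1$ the quantities $\lambda$ and $A/A_U$ of $\mathbf g_a$ have positive derivatives in $a$, and
\[
\frac{\lambda}{\lambda_\GL}=\ell_a+O(n^{-1/4}),\qquad n\log\frac A{A_U}=-\log\langle e^{P_a}\rangle+O(n^{-1/4}).
\]
As $a\to0$,
\[
\frac{\lambda}{\lambda_\GL}=1+\alpha_na^2+O(a^4),\qquad \frac A{A_U}=1+\frac{\gamma_n}na^4+O(a^6),
\]
where $\alpha_n=\frac1{24}+O(n^{-1/4})$ and $\gamma_n=\frac1{96}+O(n^{-1/4})$.
\item For every $\Lambda>1$ there is $n_0$ with the following property. If $n\ge n_0$, $L>0$ and
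\[
\Lambda^{-n}M_\GL(L)\le M<M_\GL(L),
\]
then there is a non-uniform black string of period $L$ and mass $M$ with $A>A_U$. Its free energy is smaller than that of the uniform string with the same $L$ and $\kappa$.
\end{enumerate}
\end{theorem}

Our proof gives no explicit $n_0$, so it does not confirm the value $D=14$. We also make no claim about the dynamical stability of these solutions.

The plan comes from Yamazaki's study \cite{Y} of line standing waves of a nonlinear Schr\"odinger equation at the critical period. There the outcome is decided by the change of the $L^2$ norm along the symmetry breaking branch. Its sign involves a resolvent which is not explicit. Yamazaki finds the sign in a small amplitude limit, in which the negative eigenvalue tends to zero and the projection onto one eigenfunction dominates. Equation \eqref{E} is scale invariant and has no such limit, but $1/n$ can play the same role. For $r_0=n$ the geometry near the horizon converges to the two-dimensional black hole, that is, Hamilton's cigar \cite{EGT}. At the same time $k_\GL^2\sim1/n$ \cite{KS}, and the eigentensor becomes explicit.

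What must be supplied are estimates for the Einstein equation which are uniform in the dimension. We work in the DeTurck gauge, as in \cite{HKW,FLW}, and measure tensors in the Hilbert--Schmidt norm. The reduction to an equation for $P$ is of the kind used by Pacard and Ritor\'e \cite{PR} for phase transition layers. The passage from the mass to the area uses the first law, as in Harmark and Obers \cite{HO}.

Section 2 treats the effective equation, the approximate solutions and the linearized operator. Theorem \ref{main1} is proved in Section 3 and Theorem \ref{main2} in Section 4.

\section{Preliminaries}

We begin with the effective equation.

\begin{proof}[Proof of Proposition \ref{ode}]
The formula $q=\operatorname{sgn}(p)\sqrt{2+2(p-1)e^p}$ defines a diffeomorphism from $\R$ onto $(-\sqrt2,\infty)$. Put $\Psi(q)=e^{p/2}dp/dq=q/(pe^{p/2})$. The equation $p''+\frac12(p')^2+p=0$ conserves $e^p(p')^2+q^2=\Psi^2(q')^2+q^2$. For $|b|<\sqrt2$ let $p_b$ be the even solution with $q=b$ at the origin. Writing $q=b\cos\vartheta$, we find that it has period $2\pi\ell(b)$, where
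\[
\ell(b)=\frac1{2\pi}\int_0^{2\pi}\Psi(b\cos\vartheta)\,d\vartheta .
\]
We have
\[
\Psi^2=2\int_0^1(1-u)e^{-up}du,\qquad
\frac{d\Psi}{dq}=\frac{e^{-p/2}}2\frac{d(\Psi^2)}{dp}=-\int_0^1u(1-u)e^{-(u+1/2)p}du .
\]
Hence $\Psi''>0$, $\Psi(0)=1$ and $\Psi''(0)=1/6$. So $\ell(b)$ is even, $\ell''>0$, and $\ell(b)=1+b^2/24+O(b^4)$.

The function $a=\frac12(p|_{q=b}-p|_{q=-b})=b+O(b^3)$ is an odd diffeomorphism from $(-\sqrt2,\sqrt2)$ onto $\R$. We set $\ell_a=\ell(b)$ and $P_a(y)=p_b(\ell_ay)$. As $b\to\sqrt2$, $p_b$ converges locally uniformly to the solution $1-y^2/2$, which is not periodic. Therefore $\ell_a\to\infty$.
\end{proof}

Put $Q_a=P_a/a$ for $a\neq0$ and $Q_0=\cos y$. For even $Q\in C^{2,1/2}(\T)$ with $Q(0)-Q(\pi)=2$ define
\[
\mathcal F(a,Q,\ell)=Q''+\frac a2(Q')^2+\ell^2Q .
\]

\begin{lemma}\label{nondeg}
For every $a$, the derivative of $\mathcal F$ in $(Q,\ell)$ at $(a,Q_a,\ell_a)$ is an isomorphism onto the even functions in $C^{0,1/2}(\T)$.
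\end{lemma}

\begin{proof}
The operator is Fredholm of index zero. Let $(f,c)$ be in its kernel; then $f(0)=f(\pi)$. If $a=0$, then $f''+f=-2c\cos y$, which gives $c=0$ and $f=0$.

If $a\ne0$, then $(af,c)$ solves the linearization of \eqref{eff} and $f'(0)=0$. So it is tangent to the family $(p_b(\ell y),\ell)$, with $b$ and $\ell$ independent. The condition $f'(\pi)=0$ says that it annihilates the differential of $\ell p_b'(\pi\ell)$. This differential is not zero, because $p_b''(\pi\ell_a)=-p_b(\pi\ell_a)\ne0$. Hence $(af,c)$ is a multiple of $\partial_a(P_a,\ell_a)$, and $f(0)=f(\pi)$ forces the multiple to be zero.
\end{proof}

\subsection{Approximate solutions}

We shall construct Riemannian Ricci-flat metrics on $B\times S^m$, where $B=\R^2\times\T$. For $x\in\R^2$ let $s=|x|^2$ and let $\theta$ be the polar angle. Put $\e=n^{-1/2}$. The parameters $(P,\ell)$ range over
\[
\mathcal U=\{(P,\ell):\ P\text{ even},\ \|P\|_{C^{2,1/2}(\T)}<C_0,\ C_0^{-1}<\ell<C_0\},
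\]
where $C_0$ is fixed. Constants may depend on $C_0$ but not on $n$, and $n$ is always large.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We set
\[
z=\ell\sqrt n\,y,\quad \mu=e^{P(y)},\quad R=1+s+\chi(s/n^8)(\mu-1),\quad r=nR^{1/n},\quad \psi=\frac{\chi(s)P}n,\quad v=\frac\mu{\mu+s},
\]
and
\begin{equation}\label{approx}
\hat g=g_B+r^2d\Omega^2,\qquad g_B=g_2+dz^2,\qquad g_2=\frac{4s}Re^{2\psi}d\theta^2+\frac{R^{2/n}}{sR}ds^2 .
\end{equation}
For $s\le n^8$ we have $R=\mu+s$. The metric is regular at $x=0$, since for $s\le1$
\[
g_2=\frac{4\mu^{2/n}}R|dx|^2+\frac{R^{2/n}-\mu^{2/n}}{sR}ds^2 .
\]
If $P=0$, then $\hat g$ is the Riemannian uniform string with $r_0=n$ and Euclidean time $\tau=2\theta$. For every $P$ it agrees with that metric on $s\ge2n^8$. The volume form and the Laplacian on functions of $(s,z)$ are
\begin{gather}
dV_{\hat g}=2n^me^\psi R^{2/n}\,ds\,d\theta\,dz\,dV_{S^m},\label{vol}\\
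\hat\Delta u=u_{zz}+\Bigl(\psi+\frac2n\log R\Bigr)_zu_z+R^{-2/n}e^{-\psi}\partial_s(e^\psi sRu_s).\label{lap}
\end{gather}

Unless stated otherwise, tensors are invariant under $O(2)\times O(m+1)$ and under $y\mapsto-y$. We identify a symmetric tensor
\[
h=h_B+\frac\varphi{\sqrt m}\,r^2d\Omega^2
\]
with the pair $(h_B,\varphi)$ on $B$. Its Hilbert--Schmidt norm is then given by $|h|^2=|h_B|^2+\varphi^2$. We write $h_2$ for the restriction of $h_B$ to the $x$-planes and $\tr_2h$ for the $g_2$-trace of $h_2$.

To define norms, lift $\zeta=\sqrt n\,y$ and $\theta$ to $\R$. We use the chart $(x,\zeta)$ on $\{s<9\}$, to which we assign $s_0=\sigma=1$. For every $s_0\ge3$ we use the chart
\[
\bigl(\log(s/s_0),\ \theta/\sigma,\ \zeta/\sigma\bigr),\qquad |\log(s/s_0)|<1,\qquad \sigma=s_0^{1/n}.
\]
In these charts $\sigma^{-2}g_B$ and its inverse are uniformly bounded in $C^{2,1/2}$; note that $\sigma\le2$ wherever $g_B$ depends on $y$. For a covariant tensor $T$ of rank $i$ on $B$ put
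\[
\|T\|_{C^j_\delta}=\sup_{\text{charts}}s_0^\delta\,\|\sigma^{-i}T\|_{C^{j,1/2}} .
\]
Our spaces of pairs are
\[
X=C^2_{3/4},\qquad Y=C^0_{3/4+2/n}.
\]
Let $H$ be the space of even functions on $\T$, with the $C^{0,1/2}$ norm in the variable $\zeta$. Then
\begin{equation}\label{holder}
\|f\|_H\le \|f\|_{C^{0,1/2}(\T)}\le Cn^{1/4}\|f\|_H .
\end{equation}

The notation $T=\OO(\e^j)$ in a Banach space means that $T$ is a smooth function of the parameters, and that $T$ and each of its Fr\'echet derivatives are bounded by a constant times $\e^j$. The coefficients in this section are explicit smooth functions of $x$, $\ell$, $P$, $P_z=\e P'/\ell$ and $P_{zz}=\e^2P''/\ell^2$. Differentiation in $(P,\ell)$ changes neither their order in $\e$ nor their decay in $s$.

Let $\omega=d\log r$ and $\beta=h_B(\omega^\sharp,\cdot)-m^{-1/2}\varphi\,\omega$. For $V,V'$ tangent to $S^m$ and $E$ tangent to $B$, the connection of the warped product gives $(\nabla_Vh)(V',E)=\hat g(V,V')\beta(E)$. The remaining components of $\nabla h$ are given by $\nabla^Bh_B$ and $d\varphi$. Hence
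\begin{gather}
|\nabla h|^2=|\nabla^Bh_B|^2+|d\varphi|^2+2m|\beta|^2,\label{grad}\\
\nabla^*\nabla h=-(\Delta_B+m\nabla^B_{\omega^\sharp})(h_B,\varphi)+\bigl(m(\omega\otimes\beta+\beta\otimes\omega),\,-2\sqrt m\,\omega\cdot\beta\bigr).\label{rough}
\end{gather}
Here $m\omega=\frac mn\,d\log R=\OO(1)$ in $C^1_{1/n}$. So the coefficients of the last term in \eqref{rough} are $\OO(\e^2)$ in $C^0_{2/n}$. The curvature acts by
\begin{equation}\label{curv}
\mathring Rh=\Bigl(\mathring R_Bh_B-\sqrt m\,\varphi\frac{\nabla^2r}r,\ -\sqrt m\,\frac{\nabla^2r}r\cdot h_B+n\frac{1-|dr|^2}{r^2}\varphi\Bigr),
\end{equation}
where $\nabla^2r$ is the Hessian on $B$, and $\Ric(\hat g)=\mathring R\hat g$.

For constant $\mu$, $R=\mu+s$ and $\psi=0$, the metric $g_2+r^2d\Omega^2$ is locally Schwarzschild. If $K$ is the Gauss curvature of $g_2$, then in this case
\begin{equation}\label{schw}
K=\frac m{2n}R^{-2/n}v,\qquad \nabla^2r=\frac12R^{-1/n}v\,g_2,\qquad 1-|dr|^2=v .
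\end{equation}
In general $g_B$ and $r$ differ from their values at $P=0$ by $\OO(1)$ in $C^2_1$. Therefore
\begin{equation}\label{bounds}
\mathrm{Rm}_B,\ \nabla^2r,\ 1-|dr|^2=\OO(1)\ \text{ in }C^0_1,\qquad \nabla^Bdz=\tfrac12\partial_zg_2=\OO(\e)\ \text{ in }C^1_1 .
\end{equation}

Finally we define
\[
Z=\frac v2\,g_2,\qquad \Pi h=\int_0^\infty\frac{\tr_2h}{\mu+s}\,ds .
\]
The tensor $Z$ is the limiting eigentensor, and $\Pi Z=1$. The operators $\Pi:C^0_{1/2}\to H$ and $H\ni f\mapsto fZ\in Y$ are $\OO(1)$. For the second one, note that $\zeta$-dependence costs a factor $\sigma^{1/2}$ in a chart, which is absorbed by the decay of $v$.

The next lemma shows how \eqref{eff} arises.

\begin{lemma}\label{error}
We have $\Ric(\hat g)=\OO(\e^2)$ in $Y$, and
\[
\Pi\Ric(\hat g)=\frac1{n\ell^2}\Bigl(P''+\frac12(P')^2+\ell^2P\Bigr)+\OO(\e^4)\quad\text{in }H .
\]
\end{lemma}

\begin{proof}
The Ricci tensor vanishes for $s\ge2n^8$. For $n^8/3\le s\le2n^8$ it is $\OO(1/s)$ by \eqref{curv} and \eqref{bounds}, and there $1/s\le C\e^4s^{-3/4-2/n}$. So let $s\le n^8$.

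Write $\hat g=dz^2+\bar g$ and $W=\frac12\bar g^{-1}\partial_z\bar g$. The normal, mixed and tangential parts of $\Ric(\hat g)$ are
\[
-\partial_z\tr W-|W|^2,\qquad \dv W-d\tr W,\qquad \Ric(\bar g)-\partial_zW-(\tr W)W,
\]
the last one as an endomorphism. The eigenvalues of $W$ in the directions of $\theta$, $s$ and $S^m$ are
\begin{equation}\label{W}
W_\theta=P_z\Bigl(-\frac v2+\frac\chi n\Bigr),\quad W_s=P_z\Bigl(-\frac v2+\frac vn\Bigr),\quad W_\Omega=P_z\frac vn,\qquad\text{so}\quad \tr W=P_z\frac{\chi+2v}n .
\end{equation}
Since $v_s=-v/R$, the mixed component is
\begin{align*}
\Ric_{zs}&=\partial_sW_s+(W_s-W_\theta)\Bigl(\frac v{2s}+\psi_s\Bigr)+\frac{m(W_s-W_\Omega)}{nR}-\partial_s\tr W\\
&=\frac{P_z}n\Bigl[\frac v{2R}-\chi'+(v-\chi)\Bigl(\frac v{2s}+\psi_s\Bigr)\Bigr].
\end{align*}
These expressions define regular tensors at $x=0$, because $v-\chi=-s/R$ there.

The metric $\bar g$ is obtained from a Ricci-flat metric by multiplying $N_0=2\sqrt{s/R}$ by $e^\psi$. Let $\partial_\rho=R^{-1/n}\sqrt{sR}\,\partial_s$ be the unit radial field. The eigenvalues of $\Ric(\bar g)$ in the directions of $s$, $\theta$ and $S^m$ are then
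\[
J:=-\psi_{\rho\rho}-2(\log N_0)_\rho\psi_\rho-\psi_\rho^2,\qquad J-m(\log r)_\rho\psi_\rho,\qquad -(\log r)_\rho\psi_\rho .
\]
They are supported in $1\le s\le2$ and are $\OO(\e^2)$, $\OO(\e^2)$ and $\OO(\e^4)$. This proves the first assertion.

Up to $\OO(\e^4)$ we have $J=-sR\psi_{ss}-\frac12(3R-s)\psi_s$ and $m(\log r)_\rho\psi_\rho=s\psi_s$. Since $vP_z=\partial_z\log R$,
\[
\tr_2\Ric(\hat g)=-\frac PnR\,(2s\chi''+3\chi')+\partial_z^2\log R+\OO\bigl(\e^4(1+s)^{-1}\bigr).
\]
The second assertion follows from
\[
\int_0^\infty(2s\chi''+3\chi')\,ds=-1,\qquad
\int_0^\infty\frac{\partial_z^2\log(\mu+s)}{\mu+s}\,ds=\frac{\mu_{zz}}\mu-\frac{\mu_z^2}{2\mu^2}=P_{zz}+\frac12P_z^2 .\qedhere
\]
\end{proof}

\subsection{The linearized operator}

Let $\Delta_Lh=\nabla^*\nabla h-2\mathring Rh+\Ric\circ h+h\circ\Ric$ be the Lichnerowicz Laplacian of $\hat g$. We have $K=v/2+\OO(\e)$ in $C^0_{1/2}$. Indeed, for $s\le n^8$ this follows from \eqref{schw}, $\psi=\OO(\e^2)$ and $R^{-2/n}-1=\OO(\e^2\log(2+s))$. For larger $s$, both $K$ and $v$ are $\OO(\e)$ in that norm. By \eqref{bounds} and the Gauss--Codazzi equations, all other curvatures of $g_B$ are $\OO(\e)$ in $C^0_1$. Since $r\ge n/2$, formula \eqref{curv} and Lemma \ref{error} give
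\begin{equation}\label{lich}
\Delta_Lh=\nabla^*\nabla h-v\bigl((\tr_2h)g_2-h_2\bigr)+Sh ,
\end{equation}
where $S$ is of order zero, with coefficients $\OO(\e)$ in $C^0_{1/2}$.

\begin{lemma}\label{commute}
As an operator from $X$ to $H$, $\ \Pi\Delta_L+\partial_z^2\Pi=\OO(\e)$.
\end{lemma}

\begin{proof}
Let $u=\tr_2h=h_B\cdot(g_B-dz^2)$. We compute modulo operators which are $\OO(\e)$ from $X$ to $C^0_{1/2}$. By \eqref{rough}, \eqref{bounds} and \eqref{lich}, $\tr_2\Delta_Lh\equiv-\hat\Delta u-vu$. By \eqref{lap},
\[
-\hat\Delta u-vu\equiv-u_{zz}+\mathcal Au,\qquad \mathcal Au:=-\partial_s\bigl(s(\mu+s)u_s\bigr)-vu .
\]
The operator $\mathcal A$ annihilates $(\mu+s)^{-1}$. As $u$ and $su_s$ tend to zero at infinity, two integrations by parts give $\int_0^\infty(\mu+s)^{-1}\mathcal Au\,ds=0$. Finally, each term in the commutator of $\partial_z^2$ with $(\mu+s)^{-1}$ contains $P_z$ or $P_{zz}$.
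\end{proof}

We remove the small eigenvalues of $\Delta_L$ by setting
\[
\LL h=\Delta_Lh+(\Pi h)Z .
\]

\begin{proposition}\label{inverse}
For large $n$ and $(P,\ell)\in\mathcal U$, the operator $\LL:X\to Y$ is invertible, and $\LL^{-1}=\OO(1)$.
\end{proposition}

\begin{proof}
By \eqref{rough} and \eqref{lich}, $\LL=\OO(1)$. So it suffices to prove invertibility and a uniform bound for $\|\LL^{-1}\|$.

\emph{Step 1.} If $R_s\equiv1$, then
\[
\partial_s\bigl(sR\,\partial_sR^{-3/4}\bigr)=-\frac34\Bigl(1-\frac{3s}{4R}\Bigr)R^{-3/4}\le-\frac3{16}R^{-3/4}.
\]
All other contributions to $\hat\Delta R^{-3/4}$ in \eqref{lap} are $O(\e^2R^{-3/4})$ and are supported in $s\le2n^8$. Hence
\[
\hat\Delta R^{-3/4}\le-\tfrac18R^{-3/4-2/n}.
\]
Given $f\in Y$, solve $\nabla^*\nabla h=f$ on $\{s<j\}$ with zero boundary values. The solution is invariant by uniqueness. Kato's inequality $\hat\Delta|h|\ge-|f|$ and the maximum principle give $|h|\le C\|f\|_YR^{-3/4}$.

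By \eqref{rough}, in each chart $\sigma^2\nabla^*\nabla$ is a uniformly elliptic system in three variables. It has scalar principal part and uniformly bounded $C^{0,1/2}$ coefficients. So the interior Schauder estimates hold with constants independent of $n$. Letting $j\to\infty$, we obtain a solution with $\|h\|_X\le C\|f\|_Y$. It is unique by the maximum principle.

By \eqref{lich}, $\LL-\nabla^*\nabla$ is uniformly bounded from $C^0_{1/2}$ to $Y$. The embedding $X\subset C^0_{1/2}$ is compact. Therefore $\LL$ is Fredholm of index zero, and
\begin{equation}\label{apriori}
\|h\|_X\le C\|\LL h\|_Y+C\|h\|_{C^0_{1/2}} .
\end{equation}

\emph{Step 2.} Suppose that the proposition fails. Then there are $n_j\to\infty$, $(P_j,\ell_j)\in\mathcal U$ and $h_j$ with $\|h_j\|_X=1$ and $\|\LL h_j\|_Y\to0$. By \eqref{apriori}, $\|h_j\|_{C^0_{1/2}}$ is bounded below. The chart at $s_0$ contributes at most $Cs_0^{-1/4}$ to this norm. By interpolation, $|h_j|$ is therefore bounded below at points with bounded $s$.

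Translate these points to $z=0$ and pass to a subsequence. Locally $\mu$ tends to a positive constant, $g_2$ tends to the cigar metric $4|dx|^2/R$ with $R=\mu+s$, and $m\omega$ tends to $d\log R$. The $h_j$ converge in $C^2_{\rm loc}$ to an $O(2)$-invariant pair $h\ne0$ on $\R^2\times\R$. This pair and its first two covariant derivatives are $O(R^{-3/4})$, uniformly in $z$. By \eqref{rough}, \eqref{lich} and dominated convergence,
\[
h_{zz}=-R^{-1}\dv_2(R\nabla_2h)-v\bigl((\tr_2h)g_2-h_2\bigr)+(\Pi h)Z ,
\]
where $\nabla_2$ and $\dv_2$ refer to the cigar.

Write $h=\frac u2g_2+h'$ with $u=\tr_2h$, and put $I(z)=\int_0^\infty|h|^2ds$. The measure $R\,dV_{g_2}$ equals $2\,ds\,d\theta$. We integrate by parts and use
\begin{equation}\label{ground}
\int_0^\infty(sRu_s^2-vu^2)\,ds=\int_0^\infty\frac sR\bigl((Ru)_s\bigr)^2ds .
\end{equation}
All boundary terms at infinity are $O(s^{-1/2})$. The result is
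\[
\frac12I''=\int_0^\infty\Bigl(|h_z|^2+|\nabla_2h'|^2+v|h_2'|^2+\frac s{2R}\bigl((Ru)_s\bigr)^2\Bigr)ds+\frac\mu2(\Pi h)^2 .
\]
Thus $I$ is convex and bounded on $\R$, so it is constant and every term on the right vanishes. Then $h'$ is parallel and decays, so $h'=0$. Also $Ru$ is constant and $\Pi h=0$, so $u=0$. This contradicts $h\ne0$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

Fix $a_1$, and choose $C_0$ so that $(P_a,\ell_a)\in\mathcal U$ for $|a|\le a_1$. For $g=\hat g+h$ put
\[
\xi^k=g^{ij}(\Gamma^k_{ij}-\hat\Gamma^k_{ij}),\qquad \mathcal E(h)=2\Ric(g)-\Lie_\xi g .
\]
We first check that the nonlinear terms do not grow with the dimension.

\begin{lemma}\label{nonlinear}
We have $\mathcal E(h)=2\Ric(\hat g)+\Delta_Lh+\mathcal N(h)$, where $\mathcal N$ vanishes to second order at $h=0$. On a ball of $X$ whose radius is independent of $n$, $\mathcal N=\OO(1)$ in $Y$ as a function of $(h,P,\ell)$.
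\end{lemma}

\begin{proof}
Let $\nabla$ be the connection of $\hat g$, and normalize the curvature by $\hat g^{ab}\hat R_{iajb}=\Ric(\hat g)_{ij}$. Shi's formula \cite[Lemma 2.1]{Shi} states that
\begin{align*}
\mathcal E_{ij}={}&-g^{ab}\nabla_a\nabla_bh_{ij}+g^{ab}\hat g^{pq}(g_{ip}\hat R_{jaqb}+g_{jp}\hat R_{iaqb})\\
&-\tfrac12g^{ab}g^{pq}\bigl(\nabla_ih_{pa}\nabla_jh_{qb}+2\nabla_ah_{jp}\nabla_qh_{ib}-2\nabla_ah_{jp}\nabla_bh_{iq}\\
&\hspace{5.5em}-2\nabla_jh_{pa}\nabla_bh_{iq}-2\nabla_ih_{pa}\nabla_bh_{jq}\bigr).
\end{align*}
The constant and linear terms are as claimed. In an adapted orthonormal frame, $g^{-1}-\hat g^{-1}=\sum_{j\ge1}(-h)^j$. This is an analytic function of the pair $(h_B,\varphi)$, bounded uniformly in $m$ for $|h|\le1/2$.

In the first term, $g^{-1}-\hat g^{-1}$ is contracted with the second derivatives of the pair along $B$ and with the trace of $\nabla^2h$ over $S^m$. Up to sign, that trace is the part of \eqref{rough} other than $\Delta_B$, so its coefficients are bounded. The second term is built from $h$, $\Ric(\hat g)$ and $\mathring R(g^{-1}-\hat g^{-1})$ by composition. It is controlled by \eqref{curv}, \eqref{bounds} and Lemma \ref{error}.

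In the remaining terms every contraction joins the two different factors $\nabla h$. By the Cauchy--Schwarz inequality, their part of degree $j$ in the undifferentiated $h$ has norm at most $5(j+1)|h|^j|\nabla h|^2$. By \eqref{grad}, they therefore form a quadratic expression in $(\nabla^Bh_B,d\varphi,\sqrt m\,\beta)$ whose coefficients are analytic in $(h_B,\varphi)$, uniformly in $m$. The number of these variables does not depend on $m$. The lemma now follows chart by chart, since $C^{0,1/2}$ is a Banach algebra.
\end{proof}

Next we reduce the equation $\mathcal E(h)=0$ to an equation for $P$.

\begin{proposition}\label{reduction}
For large $n$ there are maps $h(P,\ell)=\OO(\e^2)$ in $X$ and
\[
\mathcal R_n(P,\ell)=P''+\tfrac12(P')^2+\ell^2P+\OO(n^{-1/4})\quad\text{in }C^{0,1/2}(\T),
\]
defined on $\mathcal U$, with the following properties. Both vanish for $P=0$, and both commute with the translation $y\mapsto y+\pi$. If $\mathcal R_n(P,\ell)=0$, then $g=\hat g+h$ satisfies $\xi=0$ and $\Ric(g)=0$.
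\end{proposition}

\begin{proof}
We solve
\begin{equation}\label{modified}
\mathcal E(h)+(\Pi h)Z=0 .
\end{equation}
With $h=\e^2\tilde h$, this reads
\[
\tilde h=-\LL^{-1}\bigl(2\e^{-2}\Ric(\hat g)+\e^{-2}\mathcal N(\e^2\tilde h)\bigr).
\]
By Lemma \ref{error}, Proposition \ref{inverse} and Lemma \ref{nonlinear}, the first term is $\OO(1)$ and the second is $\OO(\e^2)$ on bounded sets. The contraction principle with parameters gives a unique solution $\tilde h=\OO(1)$ in a large fixed ball. By uniqueness, it vanishes for $P=0$ and commutes with the translation.

Put $f=\Pi h$ and $\mathcal R_n=\frac12n\ell^2(f_{zz}-f)$. Applying $\Pi$ to \eqref{modified} and using Lemma \ref{commute}, we get
\[
f_{zz}-f=2\Pi\Ric(\hat g)+\OO(\e^3)\quad\text{in }H .
\]
Lemma \ref{error} and \eqref{holder} give the expansion of $\mathcal R_n$.

Suppose that $\mathcal R_n=0$. Since $f$ is periodic, $f=0$, and so $2\Ric(g)=\Lie_\xi g$. We conclude as in \cite{FLW}. The Bianchi identity gives $\Delta_g\xi+\Ric(g)\xi=0$ in the sense of distributions, and so $\xi\in C^{2,1/2}_{\rm loc}$. Consequently
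\[
\Delta_g|\xi|^2+\xi(|\xi|^2)=2|\nabla^g\xi|^2\ge0 .
\]
As $\xi$ tends to zero at infinity, the maximum principle gives $\xi=0$.
\end{proof}

\subsection{Proof of (i) of Theorem \ref{main1}}

We divide by the amplitude, as in Crandall and Rabinowitz \cite{CR}. Let
\[
\mathcal F_n(a,Q,\ell)=\int_0^1D_P\mathcal R_n(uaQ,\ell)\,Q\,du .
\]
Then $a\mathcal F_n=\mathcal R_n(aQ,\ell)$. Also $\mathcal F_n=\mathcal F+\OO(n^{-1/4})$ near the compact curve $(a,Q_a,\ell_a)$, $|a|\le a_1$. By Lemma \ref{nondeg} and the implicit function theorem, $\mathcal F_n=0$ has a unique solution in a fixed small neighborhood of $(Q_a,\ell_a)$, and it satisfies
\begin{equation}\label{branch}
(Q_{a,n},\ell_{a,n})=(Q_a,\ell_a)+\OO(n^{-1/4}).
\end{equation}
From now on $(P,\ell)=(aQ_{a,n},\ell_{a,n})$, and the parameter in the symbol $\OO$ is $a$. Let $g_a=\hat g+h$ be the resulting Ricci-flat metric. By uniqueness, $g_{-a}$ is the translate of $g_a$ by $\pi$. In particular $\ell_{a,n}$ is even in $a$. The metric $g_0$ is the uniform one.

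The metric $g_a$ is analytic in harmonic coordinates \cite{DK}. By $O(2)$-invariance it has the form $N^2d\tau^2+g_\Sigma$, where $\Sigma=\{x_2=0,\ x_1\ge0\}$ and $\tau=2\theta$. Regularity at $x=0$ gives $|dN|=1/2$ on $\partial\Sigma$. So $\mathbf g_a=-N^2dt^2+g_\Sigma$ solves \eqref{E} with $\kappa=1/2$. The next lemma shows that it is a black string of period $L=2\pi\sqrt n\,\ell_{a,n}$. For $s\ge2n^8$ we regard $r$ and the point of $S^m$ as polar coordinates of $w\in\R^{n+2}$.

\begin{lemma}\label{asymptotics}
Fix a large $n$. There are smooth even functions $c_t,c_z,c_w$ of $a$ such that
\begin{equation}\label{far}
g_a=\Bigl(1-\frac{c_t}{r^n}\Bigr)d\tau^2+\Bigl(1+\frac{c_z}{r^n}\Bigr)dz^2+\Bigl(1+\frac{c_w}{r^n}\Bigr)|dw|^2+\frac{n^n}{r^n}dr^2+O(r^{-n-1/2}),
\end{equation}
and $nc_w=c_t-c_z-n^n$. The expansion may be differentiated in $a$ at fixed $(w,y)$. It may also be differentiated twice in $(w,y)$, each derivative gaining a factor $r^{-1}$.
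\end{lemma}

\begin{proof}
In this proof constants may depend on $n$. Let $\Delta_0=\Delta_w+\partial_z^2$. For large $r$ the scale $\sigma$ is comparable to $r$. So our norms are equivalent to the scale invariant H\"older norms on balls of radius $r/2$ in the universal cover. In these norms $h=O(r^{-3n/4})$, and $\hat g$ differs from the flat metric by $O(r^{-n})$. The equation $\mathcal E(h)=0$ therefore gives $\Delta_0h=O(r^{-3n/2-2})$ for the Cartesian components, with smooth dependence on $a$.

The Green function of $\Delta_0$ on $\R^{n+2}\times\T$ is a multiple of $r^{-n}$ plus an integrable, exponentially decaying term. Together with the Schauder estimates, this shows that $\Delta_0$ maps the functions of the form $cr^{-n}+O(r^{-n-1/2})$ isomorphically onto those which are $O(r^{-n-5/2})$. The isomorphism depends smoothly on $\ell$. Applying it to $h$, cut off to large $r$, we obtain $h=Cr^{-n}+O(r^{-n-1/2})$ with a constant matrix $C$, smoothly in $a$.

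By invariance, $C=(n^n-c_t)d\tau^2+c_zdz^2+c_w|dw|^2$ for some $c_t,c_z,c_w$. This gives \eqref{far}. The leading term of $\xi=0$ is $c_w=\frac12\tr C$, which is the stated relation. The coefficients are even because $g_{-a}$ is a translate of $g_a$.
\end{proof}

On the horizon the radius of $S^m$ is
\begin{equation}\label{radius}
r_H=ne^{P/n}\bigl(1+m^{-1/2}\varphi\bigr)^{1/2}=n+P+\OO(\e)=n+P_a+\OO(n^{-1/4}).
\end{equation}
The last error vanishes at $a=0$, so it is $O(|a|n^{-1/4})$. The length element along $\T$ is $(1+\OO(\e^2))dz$. Together with \eqref{branch}, this proves (i). \qed

\subsection{Proof of (ii) of Theorem \ref{main1}}

Write $g_0=\bar g+dz^2$, where $\bar g$ is the Riemannian Schwarzschild metric with $r_0=n$. Here $R=1+s$ and $v=1/R$. We have to show that $k_\GL^2=1/(n\ell_{0,n}^2)$.

First we show that $-1/(n\ell_{0,n}^2)$ is an eigenvalue of $\Delta_L^{\bar g}$. The tensor $\dot g=\partial_ag_a|_{a=0}$ solves the linearized Einstein equation. Since $\ell_{a,n}$ is even, $\dot g$ is the sum of $\partial_a\hat g$, which has compact support, and $\partial_ah\in X$. Let $\mathcal B=\dv-\frac12d\tr$. Differentiating $\xi=0$ gives $\mathcal B(\partial_ah)=0$, so $\mathcal B\dot g$ has compact support.

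As in Step 1 of Proposition \ref{inverse}, there is an invariant one-form $\eta\in C^3_{3/4}$ with $\nabla^*\nabla\eta=\mathcal B\dot g$. Then $T=\dot g+\Lie_{\eta^\sharp}g_0$ satisfies $\mathcal BT=0$, and hence $\Delta_LT=0$. By \eqref{vol}, $T\in L^2$. Restrict $T$ to the slices $\R^2\times S^m$ and take the coefficient $T_1$ of $\cos y$. Then
\[
\Delta_L^{\bar g}T_1=-\frac1{n\ell_{0,n}^2}T_1 .
\]
Since $dr=0$ at $x=0$, the $S^m$ components of $T$ and $\dot g$ agree there. By \eqref{radius}, $\partial_ar_H|_{a=0}=\cos y+O(n^{-1/4})$. So $T_1\ne0$.

It remains to show that there is no other negative spectrum. Let $h=\frac u2g_2+h'$, with $u=\tr_2h$, be a compactly supported invariant tensor on $\R^2\times S^m$. By \eqref{grad}, \eqref{curv} and \eqref{schw},
\[
|\nabla h|^2\ge\tfrac12|du|^2+\bigl|d|h'|\bigr|^2,\qquad 2\mathring Rh\cdot h\le R^{-2/n}v\bigl(\tfrac12u^2+C\e|h|^2\bigr).
\]
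By \eqref{vol}, the quadratic form of $\Delta_L^{\bar g}$ is at least a positive multiple of
\[
\tfrac12\mathfrak q_{1+C\e}(u)+\mathfrak q_{C\e}(|h'|),\qquad \mathfrak q_c(u)=\int_0^\infty(sRu_s^2-c\,vu^2)\,ds .
\]
Put $\phi=Ru$ and use $v\in(0,1)$ as the variable. By \eqref{ground},
\[
\mathfrak q_c(u)=\int_0^1\bigl(v(1-v)\phi_v^2-(c-1)\phi^2\bigr)v\,dv .
\]
The Jacobi operator $-v^{-1}\partial_v(v^2(1-v)\partial_v)$ has the eigenvalues $j(j+2)$, $j\ge0$. So $\mathfrak q_1\ge0$, and $\mathfrak q_4\ge0$ on a subspace of codimension one. For large $n$ the negative spectral subspace of $\Delta_L^{\bar g}$ therefore has dimension at most one. This proves (ii). \qed

\section{Proof of Theorem \ref{main2}}

The difference $A-A_U$ is of order $a^4$ near the critical string, so its sign cannot be read off from approximate values of $A$ and $M$. We use exact identities instead. They are the Smarr relation and the first law of \cite{HO}, and we include the proofs. A dot denotes $\partial_a$.

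\begin{lemma}\label{firstlaw}
Along the family $\mathbf g_a$,
\begin{equation}\label{MA}
16\pi M=\Omega L\bigl((n+1)c_t-c_z\bigr),\qquad A=n\Omega Lc_t,\qquad 16\pi F=\Omega L(c_t-c_z),
\end{equation}
and
\begin{equation}\label{law}
\dot c_t-\dot c_z=-nc_z\frac{\dot L}L,\qquad \partial_a\log\frac A{A_U}=\frac{c_z}{c_t}\,\partial_a\log\lambda .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{far}, $16\pi M=\Omega L\bigl((n+1)n^n+n(n+1)c_w+nc_z\bigr)$. Inserting the value of $c_w$ gives the formula for $M$. The harmonic function $N$ has flux $A/2$ through the horizon and $\frac n2\Omega Lc_t$ at infinity. This gives the formulas for $A$ and $F$.

Let $T=\dot g_\Sigma$. Each $g_\Sigma$ is scalar flat. The linearization of this fact and the static equations show that the one-form
\[
N(\dv T-d\tr T)-T(\nabla N,\cdot)+(\tr T)\,dN
\]
is divergence free on $\Sigma$. Its flux through the horizon is $2\kappa\dot A=\dot A$. At infinity, with $e=dz/|dz|$,
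\[
T=2\frac{\dot L}L\,e\otimes e+r^{-n}\bigl(\dot c_z\,dz^2+\dot c_w|dw|^2\bigr)+O(r^{-n-1/2}).
\]
To leading order, the radial components of $\dv(e\otimes e)$ and $dN$ are $\frac n2c_zr^{-n-1}$ and $\frac n2c_tr^{-n-1}$. The decaying part of $T$ contributes as in the computation of $M$. Equating the two fluxes, we get
\[
\dot A=\Omega L\bigl((n+1)\dot c_t-\dot c_z\bigr)+n\Omega\dot L(c_t+c_z).
\]
With $A=n\Omega Lc_t$, this is the first identity of \eqref{law}.

Put $G=(n+1)c_t-c_z=(n+1)r_U^n$, which is positive for large $n$ by Lemma \ref{charges} below. The first identity reads $c_z\dot L/L=\dot c_t-\dot G/n$. Therefore
\[
c_z\,\partial_a\log\lambda=\dot c_t-\frac{\dot G}n-\frac{c_z\dot G}{nG}=c_t\Bigl(\frac{\dot c_t}{c_t}-\frac{n+1}n\frac{\dot G}G\Bigr).
\]
Since $A/A_U=nc_t/r_U^{n+1}$, the right side is $c_t\,\partial_a\log(A/A_U)$.
\end{proof}

We now evaluate $c_t$ and $c_z$ uniformly in $n$. Of Lemma \ref{firstlaw} we use only \eqref{MA}.

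\begin{lemma}\label{charges}
We have
\[
\frac{c_t}{n^n}=\langle e^{P_a}\rangle+\OO(n^{-1/4}),\qquad \frac{nc_z}{n^n}=\ell_a^{-2}\bigl\langle e^{P_a}(P_a')^2\bigr\rangle+\OO(n^{-1/4}).
\]
\end{lemma}

\begin{proof}
Since $\varphi=\OO(\e^2)$, we have $(1+m^{-1/2}\varphi)^{m/2}=1+\OO(\e)$. Hence $dV_g=(1+\OO(\e))dV_{\hat g}$ for $g=g_a$, and $A=\Omega n^mL(\langle e^P\rangle+\OO(\e))$. By \eqref{MA} and \eqref{branch}, this gives the first formula.

Since $g$ is Ricci-flat, Bochner's formula for the closed form $dz$ reads
\[
\dv_g\Bigl(\frac12d|dz|_g^2-(\Delta_gz)\,dz\Bigr)=|\nabla^gdz|_g^2-(\Delta_gz)^2 .
\]
The period of $\tau$ is $4\pi$. So by \eqref{far} the flux at infinity is $2\pi n\Omega Lc_z$. Using \eqref{vol}, we obtain
\begin{equation}\label{bochner}
\frac{c_z}{n^n}=2\Bigl\langle\int_0^\infty\bigl(|\nabla^gdz|_g^2-(\Delta_gz)^2\bigr)\bigl(1+\OO(\e)\bigr)R^{2/n}ds\Bigr\rangle .
\end{equation}
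The $\hat g$-Hessian of $z$ is $W$, and $|\Gamma-\hat\Gamma|\le C|\nabla h|$. By \eqref{W} and \eqref{grad},
\[
\nabla^gdz=-\tfrac12P_zv\,g_2+\OO(\e^2)\quad\text{in }C^0_{3/4}.
\]
This also holds for $s\ge n^8$, where $W$ and $P_zv$ are themselves $\OO(\e^2)$ in this norm. Since $\xi=0$, we have $\Delta_gz=g^{ij}W_{ij}=\tr W+(g^{-1}-\hat g^{-1})\cdot W$. This is $\OO(\e^3)$ in $C^0_{3/4}$, because $\tr W=(\psi+\frac2n\log R)_z$.

The function $R^{-3/2+2/n}$ is uniformly integrable, and $\int_0^\infty v^2R^{2/n}ds=\mu+\OO(\e^2)$. So \eqref{bochner} gives
\[
c_z/n^n=\langle\mu P_z^2\rangle+\OO(\e^3).
\]
As $P_z=\e P'/\ell$, the second formula follows from \eqref{branch}.
\end{proof}

\subsection{Proof of (i) of Theorem \ref{main2}}

By \eqref{U} and \eqref{MA},
\[
n\log\frac{r_U}n=\log\frac{c_t}{n^n}+\log\Bigl(1-\frac{c_z}{mc_t}\Bigr),\qquad
n\log\frac A{A_U}=-\log\frac{c_t}{n^n}-m\log\Bigl(1-\frac{c_z}{mc_t}\Bigr).
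\]
By Lemma \ref{charges}, $c_z/c_t=\OO(1/n)$. This gives the stated formula for $n\log(A/A_U)$, and also $\log(r_U/n)=\OO(1/n)$. By \eqref{branch} and Theorem \ref{main1}(ii),
\begin{equation}\label{lambda}
\log(\lambda/\lambda_\GL)=\log\ell_a+\OO(n^{-1/4}).
\end{equation}

The functions $\lambda$, $c_t$ and $c_z$ are even in $a$, and $c_z=0$ at $a=0$. For a smooth even function $f$, both $|\dot f(a)/a|$ and $|f(a)-f(0)|/a^2$ are at most $\sup|\ddot f|$. We apply this to the errors in \eqref{lambda} and in Lemma \ref{charges}. Uniformly for $|a|\le a_1$, we obtain
\begin{equation}\label{signs}
\frac{\partial_a\log\lambda}a=\frac{\partial_a\log\ell_a}a+O(n^{-1/4}),\qquad
\frac{nc_z}{a^2c_t}=\frac{\langle e^{P_a}(Q_a')^2\rangle}{\ell_a^2\langle e^{P_a}\rangle}+O(n^{-1/4}).
\end{equation}
By Proposition \ref{ode}, the two leading terms are continuous and positive on $[0,a_1]$. Their values at $a=0$ are $1/12$ and $1/2$.

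Thus for large $n$ we have $\dot\lambda>0$ and $c_z>0$ on $(0,a_1]$. By \eqref{law}, $A/A_U$ has a positive derivative there as well. At $a=0$ we have $\lambda=\lambda_\GL$ and $A=A_U$. Integrating \eqref{signs} and \eqref{law} from $a=0$ gives the two expansions, with
\[
\alpha_n=\frac12\cdot\frac1{12}+O(n^{-1/4}),\qquad \gamma_n=\frac14\cdot\frac1{12}\cdot\frac12+O(n^{-1/4}).
\]
This proves (i). \qed

\subsection{Proof of (ii) of Theorem \ref{main2}}

By Proposition \ref{ode} we can choose $a_1$ with $\ell_{a_1}>\Lambda$. By (i), for large $n$ the ratio $\lambda/\lambda_\GL$ takes every value in $(1,\Lambda]$ as $a$ runs over $(0,a_1]$. Given $L$ and $M$ as in the statement, choose $a>0$ with
\[
\lambda/\lambda_\GL=(M_\GL(L)/M)^{1/n}.
\]
Then $\mathbf g_a$ is non-uniform by Theorem \ref{main1}, and $A>A_U$ by (i).

The argument for \eqref{signs}, applied to \eqref{branch}, shows that the period of $\mathbf g_a$ has a positive derivative on $(0,a_1]$. By \eqref{law} and $c_z>0$, the function $c_t-c_z$ is strictly decreasing there. By \eqref{MA}, the free energy per unit length of $\mathbf g_a$ is therefore smaller than that of $\mathbf g_0$, which is uniform and has the same $\kappa$.

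Finally we rescale $\mathbf g_a$ so that its period is $L$. Both inequalities are preserved, and the mass becomes $M$ by \eqref{mass-lambda}. \qed

\end{document}
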